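\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}
  {\begin{proof}\renewcommand{\qedsymbol}{$\boxdot$}}{\end{proof}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\supp}{supp}

\title{Efficient edit-correcting codes below the Gilbert--Varshamov bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1965, Levenshtein proved that binary codes of length $n$ can correct $t$ deletions with redundancy $2t\log n+O(1)$. En Gad recently lowered this existence bound to $(2t-1)\log n+O(\log\log n)$, while polynomial-time constructions have only just reached $2t\log n$. For every fixed $t$, we construct codes of redundancy $(2t-1)\log n+O(\log\log n)$ with deterministic polynomial-time encoding and decoding, thus matching En Gad's bound. They correct any $t$ insertions, deletions and substitutions and, more generally, any $t$ replacements of substrings of bounded length.
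\end{abstract}

\section{Introduction}

An \emph{edit} of a binary word is the insertion, deletion or substitution of one letter. A code $C\subseteq\{0,1\}^n$ \emph{corrects $t$ edits} if no word can be reached from two different codewords by at most $t$ edits each, and its \emph{redundancy} is $n-\log|C|$. We keep $t$ fixed, and call a family of codes \emph{efficient} if it has deterministic encoding and decoding algorithms which run in time polynomial in $n$.

It is a long-standing problem to construct, for every $t$, efficient codes that are as good as the codes known to exist (see, for example,~\cite{CMRS,GH}). Levenshtein~\cite{Lev} showed that the optimal redundancy for $t$ deletions lies between $t\log n-O(1)$ and $2t\log n+O(1)$, where the upper bound is the analogue of the Gilbert--Varshamov bound. Half a century later, Brakensiek, Guruswami, and Zbarsky~\cite{BGZ} found the first efficient codes of redundancy $O(\log n)$ for general $t$. The coefficient of $\log n$ was brought down to $O(t)$ by Cheng, Jin, Li, and Wu~\cite{CJLW}, to $8t$ by Sima and Bruck~\cite{SB}, and to $4t$ by Sima, Gabrys, and Bruck~\cite{SGB} (see also~\cite{LGF}). For two deletions, Guruswami and H\aa stad~\cite{GH} matched Levenshtein's coefficient.

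Both sides of the problem have moved recently. Following a logarithmic gain in the size of the code by Alon, Bourla, Graham, He, and Kravitz~\cite{ABGHK}, En Gad~\cite{EnGad} proved that there exist codes correcting $t$ edits with redundancy
\[
(2t-1)\log n+O(\log\log n).
\]
For efficient codes, Bui, Wang, Hagiwara, and Vu~\cite{BWHV} achieved $2t\log n+O(\log\log n)$, and Gabrys, Singhvi, and Yaakobi~\cite{GSY} achieved $2t\log n+O(1)$ (see also Xie and Chen~\cite{XC}). To our knowledge, no efficient construction with a coefficient below $2t$ has been published for any $t\ge2$.

We show that efficient codes attain En Gad's bound, even for a larger class of errors. A \emph{$b$-edit} replaces a substring of length at most $b$ by a word of length at most $b$, where either may be empty.

\begin{theorem}\label{thm:main}
Let $t,b\ge1$ be fixed integers. For all sufficiently large $n$, there is a code $C\subseteq\{0,1\}^n$ which corrects $t$ $b$-edits and has redundancy at most $(2t-1)\log n+O_{t,b}(\log\log n)$. These codes are efficient.
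\end{theorem}

Ordinary edits are the case $b=1$, and $b=2$ also allows transpositions of adjacent letters. Writing each symbol as $j$ bits, we get efficient codes of redundancy $(2t-1)\log_q n+O(\log\log n)$ symbols over any fixed alphabet of size $q=2^j$. The theorem does not determine the optimal coefficient, for which the lower bound remains $t$, and we make no attempt to optimise the running time.

The proof adapts the idea by which Groenland, Montgomery, Nenadov, and Sauermann~\cite{GMNS} showed that posets of maximum comparability degree $d$ have dimension $O(d\log d)$. In Section~\ref{sec:prelim}, we reduce Theorem~\ref{thm:main} to a statement about compressing or tagging a single word, Theorem~\ref{thm:dichotomy}, and explain this connection. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:dichotomy}.

\section{Preliminaries and proof overview}\label{sec:prelim}

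Fix $t$ and $b$, and put
\[
k=2t,\qquad B=4tb,\qquad c=2B+1.
\]
Two words $x$ and $y$ are \emph{close} if they can be written as
\begin{equation}\label{eq:close}
x=a_0f_1a_1\cdots f_ja_j,\qquad y=a_0f'_1a_1\cdots f'_ja_j,
\qquad\text{with } j\le k\text{ and }\sum_{i=1}^j(|f_i|+|f_i'|)\le B.
\end{equation}
We refer to the pairs $(f_i,f_i')$ as \emph{sites}. Two words of the same length $m$ are \emph{similar} if they have a common subsequence of length at least $m-2B$. Note that $0^c$ and $1^c$ are not similar.

We need the following routine facts, which are proved in the appendix. Part (d) is a simple form of the syndrome compression of~\cite{SGB}.

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{compactitem}
\item[(a)] If some word can be reached from each of $x$ and $y$ by at most $t$ $b$-edits, then $x$ and $y$ are close.
\item[(b)] If $axa'$ and $aya'$ are close, then so are $x$ and $y$.
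\item[(c)] If $x$ and $y$ are close and of equal length, then their substrings in any given interval of positions are similar.
\item[(d)] Each word $u$ of length $m\ge2$ can be given, in time $m^{O(1)}$, a label $\kappa(u)$ of $O(\log m)$ bits, in such a way that distinct similar words have different labels.
\end{compactitem}
\end{lemma}

By (d), a string of polylogarithmic length can be protected at a cost of $O(\log\log n)$ bits. We use this to protect a prefix $s$ of the data, which will serve as the seed of a hash function. Our main task is to show that each word can either be shortened or be given a short tag. Throughout, we write $\lambda=\lceil\log n\rceil$ and $\mu=\lceil\log\lambda\rceil$.

\begin{theorem}\label{thm:dichotomy}
Let $n$ be sufficiently large, and let $M=\lambda^{11}$. There are an integer $R=(k-1)\lambda+O(\mu)$ and a deterministic polynomial-time algorithm which, given a word $z$ with $2M\le|z|\le n$, either \emph{compresses} $z$ to a word $z'$ of length $|z|-c$ or \emph{accepts} $z$ and outputs a tag $\tau(z)\in\{0,1\}^R$. Moreover,
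\begin{compactitem}
\item[(i)] if $z$ is compressed, then it can be recovered from $z'$ in polynomial time, and
\item[(ii)] if $sx$ and $sy$ are both accepted, where $|s|=M$ and $x,y$ are distinct close words of equal length, then $\tau(sx)\ne\tau(sy)$.
\end{compactitem}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:dichotomy}]
Pad the labels $\kappa(u)$ of words of length less than $2M$ to a common length $R'=O(\mu)$. Our messages are the words $z_0$ of length $n-R-2cR'-c$, so the redundancy is as claimed.

To encode $z_0$, apply the algorithm repeatedly, obtaining words $z_0,z_1,\dots,z_T$, until $z_T$ is accepted or has length less than $2M$. In the first case, write $z_T=sx$ with $|s|=M$ and let $\tau=\tau(z_T)$. In the second, let $s=z_T$, let $x$ be empty, and let $\tau=0^R$. Form $\pi$ from $\kappa(s)\kappa(\tau)$ by repeating every letter $c$ times. The codeword is
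\[
s\,x\,\tau\,\pi\,1^c\,0^{cT}.
\]
It has length $n$, as $|z_T|=|z_0|-cT$. Since $T\le n$, it is found in polynomial time.

Suppose that the codewords of two messages are close. They have the same value of $T$, since otherwise the block $1^c$ of the one with smaller $T$ faces $0^c$ in the other, contrary to Lemma~\ref{lem:basic}(c). Their parts therefore occupy the same positions. The same argument, applied to each block of $\pi$, shows that they have the same $\pi$. By Lemma~\ref{lem:basic}(c) and (d), they then have the same $s$ and the same $\tau$. Their parts $x$ are now close by Lemma~\ref{lem:basic}(b), and so they are equal by (ii). Finally, the messages are equal by (i). In view of Lemma~\ref{lem:basic}(a), the code corrects $t$ $b$-edits.

To decode, list the $O(n^t)$ words of length $n$ that are within $t$ $b$-edits of the received word. For each, read off $T$ and $z_T$, undo $T$ compressions (discarding the word if this fails within the allotted time), and check whether the result encodes to this word. Only the transmitted codeword passes.
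\end{proof}

We now describe how Theorem~\ref{thm:dichotomy} is proved. A word is close to at most $\Delta=O(n^k)$ others. The general method for finding tags, behind both Lemma~\ref{lem:basic}(d) and~\cite{LGF,SGB}, goes back to Linial~\cite{Linial}. It uses a family of hash functions in which, for every word and \emph{every} set of $\Delta$ other words, some function separates the word from the whole set. This strong requirement leads to tags of about $2\log\Delta$ bits.

A requirement of the same type was the obstacle for poset dimension. The idea of~\cite{GMNS} is to use a smaller object which works for \emph{almost every} local configuration, and then to arrange by the Lov\'asz Local Lemma that none of the exceptional configurations occurs. We follow this plan, with the local lemma replaced by Moser's compression argument for it~\cite{Moser}.

Our smaller object is a single linear hash of the substring counts of $x$, as introduced by En Gad~\cite{EnGad}, with slightly more than $(k-1)\log n$ bits. It separates $x$ from almost all close words, but many \emph{collisions} remain. Heuristically, once one site of a collision is fixed there are about $n^{k-1}$ ways to choose the others, so a typical place in $x$ is involved in fewer than one collision. The collisions should therefore fall into small \emph{clusters}. If all clusters are small, then a second hash with only $O(\log\log n)$ bits, chosen greedily as in Varshamov's bound~\cite{Var}, removes them all.

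The difficulty is that the second hash depends on $x$, and yet it must be the same for any two colliding words. We achieve this by computing it from a \emph{closure} of the set of substrings of $x$, which also takes into account the collisions that other collisions make possible. Colliding words have the same closure.

The exceptional configurations are the large clusters. A cluster of rank $\rho$ can be described with roughly $(1+(k-1)\rho)\log n$ bits, whereas it imposes slightly more than $(k-1)\rho\log n$ independent linear conditions on the seed. For large $\rho$, this lets us compress the seed. The saving of one $\log n$ through the interplay of overlaps and linear independence is due to En Gad; the closure, and the compression of the seed by its clusters, are what make it algorithmic here. For the general idea of not paying for the seed of a hash function, compare the seed recycling of~\cite{BWHV}. Our removal of repeated substrings is the standard one (see~\cite{EGYM}).

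\paragraph{Notation.}
Logarithms are to base $2$, and substrings are contiguous. Implicit constants depend only on $t$ and $b$, and $n$ is always assumed to be sufficiently large in terms of them. A vector over $\F_2$ is stored as its support.

\section{Proof of Theorem~\ref{thm:dichotomy}}\label{sec:proof}

Set
\[
\ell=\lambda^3,\qquad L=(k+2)\ell,\qquad D=\lambda^4,\qquad K=\lambda^8,
\]
so that $M=K\ell$. A \emph{window} is a binary word of length $\ell$. For a word $u$, let $S(u)$ be the set of windows occurring in $u$. Let $\sigma(u)$ be the vector over $\F_2$, indexed by all windows, which records how often each of them occurs in $u$, modulo $2$. We call $x$ \emph{repeat-free} if no word of length $3\lambda$ occurs at two different positions of $x$.

Let $W$ be a set of windows. A \emph{$W$-piece} is a vector $\sigma(u)+\sigma(v)$, where $\ell\le|u|\le L$ and $S(u)\subseteq W$, and where $v$ is obtained from $u$ by at most $B$ insertions and deletions. A \emph{$W$-sum} is a sum of at most $k$ $W$-pieces. The word $u$ is determined by its length and by $k+2$ windows which cover it, so the number of $W$-sums is at most
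\begin{equation}\label{eq:count}
\bigl(1+L|W|^{k+2}(4L)^B\bigr)^k,
\end{equation}
and they can be listed in time polynomial in $|W|$ and $\lambda$. Fix an integer constant $A$ such that \eqref{eq:count} is less than $2^{A\mu}$ whenever $|W|\le\lambda^{21}$, and put
\[
r=(k-1)\lambda+A\mu+2,\qquad R=r+A\mu .
\]

Identify windows with the elements of the field $\F_{2^\ell}$, which can be constructed deterministically in time $\ell^{O(1)}$~\cite{Shoup}. A \emph{seed} $s\in\{0,1\}^M$ lists the coefficients of a polynomial $P_s$ of degree less than $K$ over this field. Let $g_s(w)\in\F_2^r$ consist of the first $r$ bits of $P_s(w)$, and define
\[
h_s(d)=\sum_{w\in\supp d}g_s(w).
\]
This is $\F_2$-linear in both $d$ and $s$. Given $s$, a \emph{$W$-collision} is a non-zero $W$-sum $d$ with $h_s(d)=0$. We call $W$ \emph{closed} if it contains the support of every $W$-collision. An intersection of closed sets is closed, so each set of windows lies in a unique smallest closed set, its \emph{closure}.

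\begin{lemma}\label{lem:difference}
Let $x$ and $y$ be distinct, close, repeat-free words of length at least $\ell$. Then $\sigma(x)+\sigma(y)$ is a non-zero $S(x)$-sum with support $S(x)\triangle S(y)$.
\end{lemma}

\begin{proof}
No window occurs twice in $x$ or twice in $y$, which gives the support. The substrings of $x$ of length $\ell-1$ are also distinct. Hence the first window of $x$ is the only member of $S(x)$ whose first $\ell-1$ letters do not end a member of $S(x)$, and each later window is determined by its overlap with the previous one. Thus $S(x)$ determines $x$. The same holds for $y$, so $S(x)\ne S(y)$.

In~\eqref{eq:close}, merge any two consecutive sites that are separated by fewer than $\ell$ letters. Extend each merged site by $\ell$ letters in both directions, stopping at the ends of the word. This gives at most $k$ pairs $(u,v)$, where $u$ is a substring of $x$ with $\ell\le|u|\le(k+1)\ell+B\le L$, and $v$ arises from $u$ by at most $B$ insertions and deletions. Turn $x$ into $y$ one merged site at a time. Each replacement affects only windows inside $u$ and $v$, and so it changes $\sigma$ by $\sigma(u)+\sigma(v)$.
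\end{proof}

The closure of $S(x)$ contains windows which do not occur in $x$, and we need to place these along $x$ as well. A \emph{template} for $x$ is a sequence $X$ obtained from $x$ by marking some letters and inserting further marked letters. Each original letter has its \emph{position} in $x$, and an inserted letter takes the position of a letter next to it, so that positions are non-decreasing along $X$. A \emph{reading} of a word is an occurrence of it as a subsequence of $X$ which, between its first and last letters, skips only marked letters. A reading remains a reading when more letters are marked or inserted. We call $X$ \emph{sparse} if, for every $p$, at most $kB\lambda$ marked letters have positions in $[p,p+2L]$.

\begin{lemma}\label{lem:readings}
Let $X$ be a sparse template for a repeat-free word $x$.
\begin{compactitem}
\item[(a)] In a reading of a word of length at most $L$, any two positions differ by at most $2L$.
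\item[(b)] If $w$ has length $\ell-1$ or $\ell$, then any two readings of $w$ use the same letter of $X$ for some letter of $w$.
\item[(c)] If $|u|\ge\ell$ and every window in $S(u)$ has a reading, then so does $u$.
\end{compactitem}
\end{lemma}

\begin{proof}
If (a) fails, then the reading passes $2L$ consecutive positions, and so it uses at least $2L-kB\lambda>L$ unmarked letters, which is impossible.

For (b), we may assume that $|w|=\ell-1$. Consider the $\ell-3\lambda$ intervals of length $3\lambda$ in $w$. Call such an interval \emph{clean} for a reading if it is read from consecutive unmarked letters of $X$. By (a), a reading uses or skips at most $kB\lambda$ marked letters, and each of these spoils at most $3\lambda$ intervals. As $6kB\lambda^2<\ell-3\lambda$, some interval is clean for both readings. Consecutive unmarked letters of $X$ are consecutive in $x$, and $x$ is repeat-free, so both readings use the same letters on this interval.

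Part (c) follows by induction on $|u|$. Take a reading of $u$ without its last letter, and a reading of the last window of $u$. They both read the overlap of length $\ell-1$. By (b), we can follow the first reading up to a common letter and continue along the second.
\end{proof}

We can now prove the main lemma.

\begin{lemma}\label{lem:explore}
Given a seed $s$ and a repeat-free word $x$ with $\ell\le|x|\le n$, one of the following can be found in polynomial time.
\begin{compactitem}
\item[(I)] The closure $W$ of $S(x)$, where every window lies in the support of fewer than $2^{A\mu}$ $W$-collisions.
\item[(II)] Linearly independent vectors $d_1,\dots,d_\rho$ in the kernel of $h_s$, with $\rho\ge\lambda$ and with at most $K$ windows in the union of their supports, together with a self-delimiting string of at most
\[
\lambda+18\mu+\rho\bigl((k-1)\lambda+A\mu\bigr)
\]
bits. From this string and $x$, without knowing $s$, one can compute $d_1,\dots,d_\rho$ in polynomial time.
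\end{compactitem}
\end{lemma}

\begin{proof}
We maintain a set $W$ of windows, a list of $W$-collisions, and a template $X$. Each window in $W$ has a chosen reading, and its \emph{location} is the position of the first letter of that reading. Initially the list is empty, $W=S(x)$ and $X=x$, with the obvious readings.

In one step, we pick a $W$-collision $d$ that is not yet listed, and write it as a sum of as few $W$-pieces $\sigma(u_i)+\sigma(v_i)$ as possible. We take a reading of each $u_i$, and extend $X$ to a template $X'$ in which each $v_i$ has a reading. To do so, for every deletion we mark the deleted letter, and for every insertion we insert a marked letter next to a letter of the current reading, with the position of that letter. This marks or inserts at most $kB$ letters in all.

We then add $d$ to the list. If $d$ is not in the span of the collisions listed earlier, we call it \emph{basic}. In this case we replace $X$ by $X'$, add $\supp d$ to $W$, and choose a reading of each new window. If $d$ is not basic, then $\supp d\subseteq W$ already, and we leave $X$ and $W$ unchanged.

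At any time, consider the locations of all windows in the supports of listed collisions. Split this set of integers at every gap larger than $D$, and call the parts \emph{islands}. A collision \emph{meets} an island if a window in its support is located there. This defines a hypergraph with the islands as vertices and the listed collisions as edges, and we call its components \emph{clusters}. The \emph{rank} of a cluster is its number of basic collisions. Collisions in different clusters have disjoint supports, so the basic collisions of a cluster form a basis for the span of all its collisions.

We stop as soon as some cluster has rank at least $\lambda$, or every $W$-collision is listed.

\begin{claim}\label{claim:local}
Every step can be carried out, and the collision $d$ that it lists has the following properties.
\begin{compactitem}
\item[(a)] The locations of the windows in $\supp d$ are covered by $k$ intervals of length $4L$.
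\item[(b)] The location of each window of each $u_i$, and the position of each letter marked or inserted in forming $X'$, is within $2(k+1)L$ of the location of a window in $\supp d$.
\end{compactitem}
\end{claim}

\begin{claimproof}
We use induction on the number of steps. At the start of a step, all clusters have rank less than $\lambda$. Consider the marked letters of $X$ with positions in an interval $[p,p+2L]$. By (b) for the earlier steps, and since $(4k+6)L<D$, the basic collisions which created them all meet the same island. There are therefore at most $kB(\lambda-1)$ such letters. Hence $X$ is sparse, the required readings of the $u_i$ exist by Lemma~\ref{lem:readings}(c), and $X'$ is sparse as well.

Let $p_i$ be the position of the first letter in the reading of $u_i$. By Lemma~\ref{lem:readings}(a), the readings of $u_i$ and $v_i$, and the letters marked or inserted for them, all have positions in $[p_i,p_i+2L]$. Suppose that a window of $u_i$ or $v_i$ belongs to $W$ after the step. By Lemma~\ref{lem:readings}(b), applied in $X'$, its chosen reading has a letter with position in $[p_i,p_i+2L]$. Its location is thus within $2L$ of $p_i$. This proves (a).

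Similarly, if the supports of the $i$-th and $j$-th pieces intersect, then $|p_i-p_j|\le2L$. Join two pieces when their supports intersect. As we used as few pieces as possible, each connected component of pieces has a non-zero sum, and so it contributes a window to $\supp d$. Every $p_i$ is therefore within $2(k-1)L+2L=2kL$ of the location of a window in $\supp d$, and (b) follows.
\end{claimproof}

The next claim shows that a cluster has a short description.

\begin{claim}\label{claim:cluster}
At any time up to and including the end of the process, consider a cluster with $\iota$ islands, and let $d_1,\dots,d_\rho$ be its basic collisions in the order they were listed. Let $Q_0$ be the set of windows of $x$ which start within $(K+1)D$ of the smallest element of one of these islands, and let $Q_j=Q_0\cup\supp d_1\cup\dots\cup\supp d_j$. Then
\begin{compactitem}
\item[(a)] the supports of the collisions in the cluster contain at most $K$ windows in total,
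\item[(b)] $\iota\le1+(k-1)\rho$, and
\item[(c)] $|Q_\rho|\le\lambda^{21}$, each $d_j$ is a $Q_{j-1}$-sum, and each collision in the cluster is a $Q_\rho$-sum.
\end{compactitem}
\end{claim}

\begin{claimproof}
The support of a collision has size at most $3kL$, and any location is within $D$ of at most two islands. A step therefore merges at most $6kL$ clusters, each of rank less than $\lambda$, and so $\rho\le 6kL\lambda$. The supports in the cluster are covered by those of its basic collisions. They thus contain at most $18k^2L^2\lambda\le K$ windows, which gives (a). In particular, $\rho,\iota\le K$.

For (b), order all the collisions of the cluster so that each, apart from the first, meets an island met by an earlier one. By Claim~\ref{claim:local}(a), a collision meets at most $k$ islands. Hence the first meets at most $k$, and each later one meets at most $k-1$ new islands. A collision which meets a new island is not in the span of its predecessors in this order, so there are at most $\rho$ such collisions, counting the first. This gives $\iota\le k+(k-1)(\rho-1)$.

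For (c), we have $|Q_\rho|\le K(2(K+1)D+1)+K\le\lambda^{21}$. Let $d$ be a collision in the cluster, and let $w$ be a window of one of the words $u_i$ used when $d$ was listed. By Claim~\ref{claim:local}(b), the location of $w$ is within $D$ of that of a window in $\supp d$. By (a), each island has diameter at most $KD$, so if $w\in S(x)$ then $w\in Q_0$. Otherwise, $w$ lies in the support of a basic collision listed before $d$. That collision meets an island met by $d$, and so it is one of the $d_j$. Both remaining assertions follow.
\end{claimproof}

There are at most $n$ clusters, so $|W|\le n+nK$ throughout. By~\eqref{eq:count}, the number of steps is polynomial in $n$, and each step takes polynomial time (readings can be found by dynamic programming).

Suppose first that the process stops with every cluster of rank less than $\lambda$. Then all $W$-collisions are listed, so $W$ is closed. By induction on the steps, $W$ lies in every closed set containing $S(x)$, and so it is the closure of $S(x)$. The collisions whose supports contain a given window belong to a single cluster. By Claim~\ref{claim:cluster}(c) and the choice of $A$, there are fewer than $2^{A\mu}$ of them. This is outcome (I).

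Otherwise, take a cluster of rank $\rho\ge\lambda$, with basic collisions $d_1,\dots,d_\rho$. Write down $\rho$ and $\iota$, using $9\mu$ bits each, and then the smallest element of each island, using $\lambda$ bits each. Together with $x$, this determines $Q_0$. Then, for $j=1,\dots,\rho$, use $A\mu$ bits to give the index of $d_j$ in the lexicographically ordered list of all $Q_{j-1}$-sums. This list is determined by $Q_{j-1}$ alone, without reference to $s$. By Claim~\ref{claim:cluster}, we have obtained outcome (II).
\end{proof}

It remains to turn the two outcomes into a tag and a compression.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Write $z=sx$ with $|s|=M$, and note that $|x|\ge M\ge\ell$.

Suppose first that $x$ is not repeat-free, so that the substrings of $z$ of length $3\lambda$ at some positions $i<j$ are equal. We let $z'$ consist of the bit $0$, the numbers $i$ and $j$ in $\lambda$ bits each, a block of $\lambda-c-1$ zeros, and the word $z$ with the second occurrence removed. Then $|z'|=|z|-c$. The removed letters can be restored by copying them from left to right, even if the two occurrences overlap.

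Now suppose that $x$ is repeat-free, and apply Lemma~\ref{lem:explore}. In case (II), consider the linear map
\[
\F_2^M\to\F_2^{r\rho},\qquad s^*\mapsto\bigl(h_{s^*}(d_1),\dots,h_{s^*}(d_\rho)\bigr).
\]
By interpolation, the values of $g_{s^*}$ on any $K$ windows can be prescribed arbitrarily. As $d_1,\dots,d_\rho$ are linearly independent, the map is onto. Its kernel therefore has dimension $M-r\rho$, and it contains $s$. Write down the bit $1$, the string from (II), and the coordinates of $s$ in the reduced echelon basis of the kernel. The number of bits used is at most
\[
1+\lambda+18\mu+\rho\bigl((k-1)\lambda+A\mu\bigr)+M-r\rho
=M+1+\lambda+18\mu-2\rho\le M-c,
\]
since $\rho\ge\lambda$. Pad with zeros to exactly $M-c$ bits and append $x$ to form $z'$. From $z'$ we can read off $x$, compute $d_1,\dots,d_\rho$ and the kernel, and then recover $s$. The first bit of $z'$ tells us which kind of compression was used, so (i) holds.

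In case (I), we accept $z$. Define $\phi\colon W\to\F_2^{A\mu}$ by going through $W$ in lexicographic order. For each $w$, let $\phi(w)$ be the first value for which
\[
\phi(d):=\sum_{w'\in\supp d}\phi(w')\ne0
\]
for every $W$-collision $d$ that has $w$ as the last window of its support. Each such $d$ excludes one value, so a value is available by (I). Thus $\phi$ is non-zero on all $W$-collisions, and it depends only on $s$ and $W$. We output
\[
\tau(z)=\bigl(h_s(\sigma(x)),\,\phi(\sigma(x))\bigr)\in\{0,1\}^R.
\]

To prove (ii), let $sx$ and $sy$ be as stated there, and suppose that their tags are equal. Both $x$ and $y$ are repeat-free, and $d=\sigma(x)+\sigma(y)$ satisfies $h_s(d)=0$. By Lemma~\ref{lem:difference}, $d$ is an $S(x)$-collision with support $S(x)\triangle S(y)$. Hence $S(y)$ lies in the closure of $S(x)$ and, by symmetry, $S(x)$ lies in the closure of $S(y)$. The two closures are therefore the same set $W$, and the two tags were computed with the same function $\phi$. Since $d$ is a $W$-collision, we get
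\[
\phi(\sigma(x))+\phi(\sigma(y))=\phi(d)\ne0,
\]
a contradiction.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:basic}}

\begin{proof}
(a) The reverse of a $b$-edit is a $b$-edit, so $y$ is obtained from $x$ by at most $2t$ of them. Apply these one at a time, keeping a decomposition as in~\eqref{eq:close} of $x$ and the current word. A new $b$-edit, merged with any sites that it overlaps, increases the number of sites by at most one and their total length by at most $2b$. At the end, there are at most $2t=k$ sites, of total length at most $4tb=B$.

(b) By induction and symmetry, it is enough to remove a common first letter $\alpha$. Take a decomposition~\eqref{eq:close} of $\alpha x$ and $\alpha y$. After discarding and merging sites, we may assume that no site consists of two empty words and that $a_1,\dots,a_{j-1}$ are non-empty. If $a_0$ is non-empty, remove its first letter. If $a_0$ is empty while $f_1$ and $f_1'$ are both non-empty, remove the first letter of each. Otherwise, without loss of generality $a_0$ and $f_1$ are empty. Then $a_1=\alpha a$ and $f_1'=\alpha f$ for some words $a$ and $f$, and we replace $a_1$ by $a$ and $f_1'$ by $f\alpha$. In each case we obtain a decomposition of $x$ and $y$, with no increase in the number of sites or in their total length.

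(c) As $|x|=|y|$, we have $\sum|f_i|=\sum|f_i'|\le B/2$. Each letter of the words $a_i$ therefore has positions in $x$ and in $y$ which differ by at most $B/2$. Given an interval $I$, discard the letters of $x$ in its first $B/2$ and last $B/2$ positions, and those belonging to some $f_i$. At least $|I|-2B$ letters of $x$ in $I$ remain, and they appear in the same order in $y$ within $I$.

(d) Regard the words of length $m$ as integers less than $2^m$. There are $m^{O(1)}$ words $u'\ne u$ similar to $u$, and they can be listed in polynomial time. Each difference $u-u'$ has fewer than $m$ prime factors. The least prime $p$ which divides none of these differences is thus at most $m^{O(1)}$, and we set $\kappa(u)=(p,\,u\bmod p)$, written in two fields of fixed length. If $u'\neq u$ were similar to $u$ and had the same label, then $p$ would divide $u-u'$, contrary to its choice.
\end{proof}

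\end{document}
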